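\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,url}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\mean}{\mathfrak{m}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\vy}{\underline{y}}
\newcommand{\vb}{\underline{b}}
\newcommand{\vu}{\underline{u}}
\newcommand{\vd}{\underline{d}}
\newcommand{\val}[1]{\langle #1\rangle}
\newcommand{\Elog}{\mathbb{E}^{\log}_{x}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
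\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Monochromatic sums and products of progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It was recently shown that every finite colouring of the positive integers has a monochromatic set $\{x,y,x+y,xy\}$. We prove that $x$ and $y$ may be replaced by arbitrarily long arithmetic progressions $A$ and $B$ with the same common difference: one colour class contains $A$, $B$, $A+B$ and $A\cdot B$. We also find, in one colour, a number $y$, a polynomial progression with parameter $y$, and the dilate of that progression by $y$. In particular, $\{x,y,x+y,xy,(x+y)y\}$ is partition regular. A second dilation by $y$ is impossible, so this determines which geo-arithmetic progressions with ratio equal to their common difference are partition regular.
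\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

A basic problem of arithmetic Ramsey theory is to decide which polynomial configurations are \emph{partition regular}, meaning that every finite colouring of $\N$ has a monochromatic instance; see \cite[\S1]{Moreira}. The best known test case, Hindman's configuration $\{x,y,x+y,xy\}$ \cite{Hindman}, was settled only recently \cite{OpenAI}. One would like to know how far this can be merged with van der Waerden's theorem, and questions of this kind were raised by Bowen and Sabok \cite{BowenSabok}. We show that both variables can be replaced by progressions.

\begin{theorem}[Sums and products of progressions]\label{thm:AB}
Let $k\in\N$. In every finite colouring of $\N$ there are $k$-term arithmetic progressions $A$ and $B$, with the same common difference $d\geq1$, such that
$$
\{d\}\ \cup\ A\ \cup\ B\ \cup\ (A+B)\ \cup\ (A\cdot B)
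$$
is monochromatic.
\end{theorem}

The elements of $A\cdot B$ have the form $(x+id)(y+jd)$, so the two factors share a variable. The next result isolates this feature.

\begin{theorem}[A progression and its dilate]\label{thm:dilate}
Let $\cP\subset\Q[X]$ be a finite set of polynomials with zero constant term. In every finite colouring of $\N$ there are $x,y\in\N$ such that one colour class contains
\begin{equation}\label{eq:dilate}
y,\qquad x,\qquad xy,\qquad x+P(y),\qquad \bigl(x+P(y)\bigr)y\qquad(P\in\cP).
\end{equation}
\end{theorem}

As far as we know, even the case $\{x,y,x+y,xy,(x+y)y\}$ is new. Both theorems are deduced in \S\ref{sec:final} from the following one. Call $\cR\subset\Q_+^m$ a \emph{regular cone} if it is closed under multiplication by positive rationals, and every finite colouring of $\N$ has a class containing all the coordinates of some element of $\cR$. For example, the positive rational solutions of a homogeneous linear system satisfying Rado's columns condition form a regular cone \cite{Rado}.

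\begin{theorem}[General form]\label{thm:main}
Let $\cR\subset\Q_+^m$ be a regular cone, and let $\cP\subset\Q[X_1,\dots,X_m]$ be a finite set of polynomials with zero constant term, with $0\in\cP$. In every finite colouring of $\N$ there are $x\in\N$ and $\vy\in\cR$ such that one colour class contains
$$
y_l,\qquad x+P(\vy),\qquad \bigl(x+P(\vy)\bigr)y_l\qquad(l\in[m],\ P\in\cP).
$$
\end{theorem}

The only deep theorem used in the proof is the polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{BergelsonLeibman}. The argument uses compactness several times and gives no bounds.

\begin{remark}[A second dilation is impossible]\label{rem:sharp}
The configuration
$$
\{x,\ x+y,\ xy,\ (x+y)y,\ xy^2\}
$$
is not partition regular. Give the odd numbers one colour, and colour an even number $n$ by $\lfloor\log_{3/2}v_2(n)\rfloor$ modulo $3$. Two even numbers then differ in colour whenever the ratio of their $2$-adic valuations lies in $[3/2,2]$.

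The numbers $x$, $xy$ and $x+y$ cannot all be odd, so in a monochromatic instance both $x$ and $y$ are even. Put $a=v_2(x)$ and $b=v_2(y)$. If $a\leq b$, then $xy$ and $xy^2$ have valuations $a+b$ and $a+2b$, and differ in colour. If $a>b$, then $x+y$ and $(x+y)y$ have valuations $b$ and $2b$, and differ in colour.

Together with Theorem \ref{thm:dilate}, this shows that for $k,l\geq1$ the configuration
\begin{equation}\label{eq:geo}
\{y^i(x+jy):0\leq i\leq k,\ 0\leq j\leq l\}
\end{equation}
is partition regular if and only if $k=1$.
\end{remark}

\subsection{Previous work}
\subsubsection{Sums and products in fields}
Green and Sanders \cite{GreenSanders} found monochromatic sets $\{x,y,x+y,xy\}$ in large prime fields. Bowen and Sabok \cite{BowenSabok} did so in $\Q$, where they could also include $x+2y,\dots,x+ky$. Alweiss \cite{Alweiss} obtained all subset sums and subset products of arbitrarily many rationals.

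Bowen and Sabok ask whether their theorem extends to include the polynomial van der Waerden theorem, and whether it extends to include geometric progressions. The first question concerns the first four expressions in \eqref{eq:dilate}, so Theorem \ref{thm:dilate} contains a positive answer, over $\N$. Our concern here is the fifth expression. As for the second question, Remark \ref{rem:sharp} limits what can be true over $\N$, but we do not decide the case of $\{x,y,x+y,xy,xy^2\}$.

\subsubsection{Sums and products in the integers}
Moreira \cite{Moreira} proved that $\{x,xy\}\cup\{x+P(y):P\in\cP\}$ is partition regular. Richter and Tsinas \cite{RichterTsinas} proved a density theorem for $\{x,x+P(y),xy^s\}$, and Zhang and Zhuge \cite{ZhangZhuge} found infinite sets $A$ and $B$ with $(A+B)\cup(A\cdot B)$ monochromatic. These results do not control the colours of both variables.

The closest result to ours is the theorem of OpenAI \cite{OpenAI} that, for every $k$, some $k$-element set has all its non-empty subset sums and subset products in one colour. Theorem \ref{thm:dilate} contains the case $k=2$ and gives an independent proof of it. We do not recover the cases $k\geq3$. On the other hand, the configurations in that theorem involve no product in which a sum is a factor.

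\subsubsection{Products of progressions}
Products of additive structures are well understood when the factors have separate parameters. Monochromatic geo-arithmetic progressions $\{q^i(a+jd)\}$, with $q$ unrelated to $d$, were studied by Bergelson \cite{Bergelson} and by Beiglb\"ock, Bergelson, Hindman and Strauss \cite{BBHS}. For products of sums taken from separate sets, see \cite[\S7.1]{DiNasso}. In those settings each factor can be rescaled without disturbing the others. This freedom is absent from \eqref{eq:geo} and from Theorem \ref{thm:AB}.

\section{An outline of our argument}\label{sec:outline}

This section is informal, and nothing later depends on it. Consider $\{x,y,x+y,xy,(x+y)y\}$. We look for a solution of the shape
\begin{equation}\label{eq:shape}
x=\tau f s_i(n+h),\qquad y=\frac{b\,s_j}{\tau\,s_i},\qquad\text{so that}\qquad xy=bfs_j(n+h).
\end{equation}
Here $n$ is a very large integer, which we call the \emph{pivot}, and each of $s_1,\dots,s_K$ is divisible by a high power of its predecessors. The numbers $\tau$ and $b$ are rationals of bounded height, and $f$ comes from a short list. Finally, $h$ lies in a grid spanned by numbers such as $s_j/(fs_i^2)$, so that replacing $x$ by $x+y$ amounts to moving $h$ within the grid.

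Record the colours of $\tau fs_i(n+h)$, as $f$ varies, in a vector called the \emph{type}. A recurrence argument produces $i<j$ and $\tau,b,h$ for which $x$, $x+y$, $xy$ and $(x+y)y$ have the same type. It applies the polynomial Szemer\'edi theorem in $b$, which does not affect $x$, and then in $1/\tau$, which does not affect $xy$. The chain of multipliers comes from Moreira \cite{Moreira}. The device of rescaling the variables while a product is held fixed comes from Alweiss \cite{Alweiss}.

Let $Y$ be the set of colours appearing in the common type. If the colour of $y$ belongs to $Y$, then a suitable choice of $f$ finishes the proof. This is the idea of Bowen and Sabok \cite{BowenSabok}. We cannot control $\tau$ and $b$, so we need \emph{every} bounded multiple of $s_j/s_i$ to have its colour in $Y$. Thus $Y$ must be multiplicatively thick among the numbers available as $y$. Over $\N$ this is the main obstacle, since those numbers need not be coloured in the same way as the numbers available as $x$.

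We overcome it by taking $n$ to be a product of many random factors, which are themselves pivots of lower level. One more such factor hardly changes the distribution of $n$. So $y$ can carry a pivot of its own, and $x$, $y$ and $xy$ can be made statistically alike. In the limit, the ergodic theory of the multiplicative action supplies $s_1,\dots,s_K$ and the list of values of $f$.

Such products form a sparse set, so $n+h$ has no reason to resemble $n$. We therefore weight $n$ by $\prod_h\nu(n+h)$, where $\nu$ is the density of the pivot, and show that this weight does not bias the colour of any one point of the grid. The $W$-trick and the use of a pseudorandom weight go back to Green and Tao \cite{GreenTao}. As we recall it, the argument of \cite{OpenAI} also uses logarithmic measures on the integers coprime to $W$, together with divisor weights recording the law of a product. We claim no novelty for these devices, though we use no result from either paper.

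\subsection{Paper organisation}
The recurrence argument occupies \S\ref{sec:recurrence}. Pivots are constructed in \S\ref{sec:pivots}, and the limit is taken in \S\ref{sec:limit}. We choose the multipliers in \S\ref{sec:thick} and the value of the pivot in \S\ref{sec:grid}. These ingredients are assembled in \S\ref{sec:final}. Appendix \ref{sec:notation} lists our conventions.

\section{Recurrence for two multipliers}\label{sec:recurrence}

From now on we fix $\cR$ and $\cP$ as in Theorem \ref{thm:main}, and a colouring $c:\N\to[r]$. Let $E\geq1$ bound the degrees of the elements of $\cP$, and write $P_e$ for the homogeneous part of $P$ of degree $e$. The goal of this section is Proposition \ref{prop:recurrence}. It rests on the following result of \cite{BergelsonLeibman}.

\begin{theorem}[Polynomial Szemer\'edi]\label{thm:BL}
Let a finite-dimensional $\Q$-vector space $V$ act by measure-preserving maps $T_v$ on a probability space $(\Omega,\lambda)$. Let $p_1,\dots,p_k:\Q\to V$ be polynomials vanishing at $0$, and let $\lambda(A)>0$. Then for some $t\in\N$ we have
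\begin{equation}\label{eq:BL}
\lambda\bigl(A\cap T_{p_1(t)}^{-1}A\cap\dots\cap T_{p_k(t)}^{-1}A\bigr)>0.
\end{equation}
\end{theorem}

The theorem is usually stated for $\Z^d$. This form follows on restricting to the lattice generated by the coefficients.

Call a finite set $C\subset\Q_+$ \emph{$(\delta,k)$-recurrent} if, whenever $\lambda(A)\geq\delta$ and $p_1,\dots,p_k$ have degree at most $k$ in Theorem \ref{thm:BL}, the inequality \eqref{eq:BL} holds with $t=1/\tau$ for some $\tau\in C$. Call $C$ \emph{rich} if every $r$-colouring of $C$ has a class containing all the coordinates of some element of $\cR$. Both properties pass to supersets and to dilates by elements of $\Q_+$.

\begin{lemma}[Rich recurrent colour classes]\label{lem:rich}
Let $\delta>0$ and $k,q\in\N$.
\begin{enumerate}[\upshape(a)]
\item There is a finite set $R\subset\Q_+$, every $q$-colouring of which has a class that is both rich and $(\delta,k)$-recurrent.
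\item Let $C$ be $(\delta,k)$-recurrent, let $p_1,\dots,p_k:\Q\to V$ be polynomials of degree at most $k$ vanishing at $0$, and let $(H_N)$ be a F\o lner sequence in $V$. For large $N$, every subset of $H_N$ of density at least $\delta$ contains $h,h+p_1(1/\tau),\dots,h+p_k(1/\tau)$ for some $h$ and some $\tau\in C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We first show that $\{1,1/2,\dots,1/M\}$ is $(\delta,k)$-recurrent for large $M$. Pulling the action back along a linear map, we may assume that $V=\Q^{k^2}$ and that the $k^2$ coefficients of $p_1,\dots,p_k$ form the standard basis. Coding orbits by their visits to $A$, we may assume that $\Omega=\{0,1\}^V$ and $A=\{\omega:\omega(0)=1\}$. The invariant measures with $\lambda(A)\geq\delta$ form a compact set. By Theorem \ref{thm:BL}, it is covered by the open sets defined by \eqref{eq:BL} for $t\in\N$, and finitely many of these suffice.

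Next, every $q$-colouring of a $(\delta^q,qk)$-recurrent set has a $(\delta,k)$-recurrent class. Otherwise, take a counterexample for each class. The product of these systems, under the direct sum of the vector spaces, is a counterexample for the whole set.

By compactness there is a finite $R'\subset\N$ such that every $qr$-colouring of $R'$ has a monochromatic element of $\cR$. Every $q$-colouring of $R'$ then has a rich class. Choose $R''$ so that every $q^{|R'|}$-colouring of it has a $(\delta,k)$-recurrent class, and put $R=R'\cdot R''$. Given a $q$-colouring $\chi$ of $R$, there is a $(\delta,k)$-recurrent $C''\subset R''$ such that the colouring $a\mapsto\chi(ab)$ of $R'$ is the same for all $b\in C''$. Let $C'$ be a rich class of this colouring. Then $C'\cdot C''$ is monochromatic, and contains dilates of both $C'$ and $C''$.

(b) Suppose that there are counterexamples $A_N\subset H_N$ for infinitely many $N$. Average the point masses at the translates $1_{A_N}(\cdot+h)\in\{0,1\}^V$ over $h\in H_N$. Any weak limit is an invariant measure contradicting the recurrence of $C$.
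\end{proof}

Given $K\geq2$ and $D\geq1$, let $V_{K,D}$ be the $\Q$-vector space with basis
$$
v_{i,j,e,\alpha}\qquad(1\leq i<j\leq K,\ e\in[E],\ \alpha\in[D]).
$$
The vector $v_{i,j,e,\alpha}$ will eventually stand for $s_j^e/(f_\alpha s_i^{e+1})$. For $\tau\in\Q_+$ and a finite non-empty $C\subset\Q_+$, put
\begin{equation}\label{eq:shifts}
S_{ij}(\tau,C):=\Bigl\{\sum_{e\in[E]}\tau^{-e-1}P_e(\vb)\,v_{i,j,e,\alpha}\ :\ P\in\cP,\ \vb\in C^m,\ \alpha\in[D]\Bigr\}.
\end{equation}
This set contains $0$, because $0\in\cP$.

\begin{proposition}[Recurrence for two multipliers]\label{prop:recurrence}
Let $K\geq2$, $D\geq1$, $\kappa>0$ and $\Sigma_0\subset\Sigma:=[r]^D$. There are finite non-empty sets $\cT\subset\Q_+$ and $H\subset V_{K,D}$ with the following property. Let $\chi_{j,\tau}:H\to\Sigma$ be given for $j\in[K]$ and $\tau\in\cT$, and suppose that
\begin{equation}\label{eq:dense}
\#\bigl\{(j,h)\in[K]\times H:\chi_{j,\tau}(h)\in\Sigma_0\text{ for all }\tau\in\cT\bigr\}\geq\kappa K|H|.
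\end{equation}
Then there are $\sigma_1,\dots,\sigma_K\in\Sigma$, with $\sigma_j\in\Sigma_0$ for at least $\kappa K$ values of $j$, such that the following holds. For every $i<j$ there are $\tau\in\cT$, a rich set $C\subset\cT$ and $h\in H$, with $h+S_{ij}(\tau,C)\subset H$, for which
\begin{equation}\label{eq:types}
\chi_{i,\tau}(h+v)=\sigma_i\quad\text{and}\quad\chi_{j,b}(h+v)=\sigma_j\qquad(b\in C,\ v\in S_{ij}(\tau,C)).
\end{equation}
\end{proposition}

\begin{proof}
Write $V=V_{K,D}$ and $q=|\Sigma|$. Suppose that the claim fails for each pair $(\cT_N,H_N)$, where $\cT_N$ increases to $\Q_+$ and $(H_N)$ is a F\o lner sequence in $V$. Extend each counterexample arbitrarily to a point of $\Omega=\Sigma^{[K]\times\Q_+\times V}$. Average its translates over $H_N$, and pass to a weak limit $\lambda$. This measure is invariant under the shifts $T_v$.

For $z\in\Omega$ write $\chi_{j,\tau}(z)=z(j,\tau,0)$. By \eqref{eq:dense}, the number of $j$ such that $\chi_{j,\tau}(z)\in\Sigma_0$ for all $\tau\in\Q_+$ has mean at least $\kappa K$. So there are $J\subset[K]$ with $|J|\geq\kappa K$, and a set $A_0$ of positive measure, such that $\chi_{j,\tau}\in\Sigma_0$ on $A_0$ for all $j\in J$ and $\tau\in\Q_+$.

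Use Lemma \ref{lem:rich}(a) to choose $R_K,R_{K-1},\dots,R_1$, in that order. For $R_i$ we take $q$ colours and parameters $(\delta_i,k_i)$ satisfying
$$
\delta_i\leq q^{-|R_j|}\quad\text{and}\quad k_i\geq E+1+D|\cP||R_j|^m\qquad\text{for all }j>i.
$$
For $j=1,\dots,K$ in turn, we construct a set $A_j\subset A_{j-1}$ of positive measure, a number $t_j\in\N$, a rich $(\delta_j,k_j)$-recurrent set $C_j\subset R_j$, and $\sigma_j\in\Sigma$, such that:
\begin{enumerate}[(1)]
\item $\chi_{j,b}=\sigma_j$ on $A_j$, for all $b\in t_jC_j$;
\item for each $i<j$ there is $\tau\in t_iC_i$ such that $\bigcap_{v\in S_{ij}(\tau,t_jC_j)}T_v^{-1}A_j$ has positive measure.
\end{enumerate}

Suppose that the steps before $j$ are complete. For $i<j$, the set $S_{ij}(\tau,R_j)$ consists of the values at $1/\tau$ of at most $k_i$ polynomials, each of degree at most $k_i$ and vanishing at $0$. We apply Lemma \ref{lem:rich}(b) to each $t_iC_i$. This gives a finite non-empty $H'\subset V$ such that every subset of $H'$ of density at least $q^{-|R_j|}$ contains, for each $i<j$, a translate of $S_{ij}(\tau,R_j)$ for some $\tau\in t_iC_i$.

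Let $\Delta_t$ be the linear map of $V$ which multiplies each basis vector with third index $e$ by $t^e$. Then
\begin{equation}\label{eq:scaling}
\Delta_tS_{ij}(\tau,C)=S_{ij}(\tau,tC).
\end{equation}
Apply Theorem \ref{thm:BL} to the polynomials $t\mapsto\Delta_th$ with $h\in H'$. We obtain $t_j\in\N$ and a set $A'$ of positive measure such that, on writing $T'_h=T_{\Delta_{t_j}h}$, we have $T'_hA'\subset A_{j-1}$ for all $h\in H'$.

Each $h\in H'$ and $z\in A'$ determine a $q$-colouring $a\mapsto\chi_{j,t_ja}(T'_hz)$ of $R_j$. Shrinking $A'$, we may assume that these colourings do not depend on $z$. One of them occurs for all $h$ in a set $H''\subset H'$ of density at least $q^{-|R_j|}$. Let $C_j$ be a rich $(\delta_j,k_j)$-recurrent class of this colouring, let $\sigma_j$ be its colour, and set
$$
A_j:=\bigcup_{h\in H''}T'_hA'.
$$
Then (1) holds. For $i<j$, choose $\tau\in t_iC_i$ and $h$ with $h+S_{ij}(\tau,R_j)\subset H''$. By \eqref{eq:scaling}, the intersection in (2) contains $T'_hA'$. This completes the construction.

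Since $A_j\subset A_0$, we have $\sigma_j\in\Sigma_0$ for $j\in J$. Fix $i<j$, take $\tau$ from (2), and put $C=t_jC_j$. Since $A_j\subset A_i$, the clopen set of $z$ with
$$
\chi_{i,\tau}(T_vz)=\sigma_i\quad\text{and}\quad\chi_{j,b}(T_vz)=\sigma_j\qquad(b\in C,\ v\in S_{ij}(\tau,C))
$$
has positive measure. Hence, for large $N$ in the subsequence defining $\lambda$, a proportion of $h\in H_N$ bounded away from zero satisfies \eqref{eq:types}. All but $o(|H_N|)$ of these have $h+S_{ij}(\tau,C)\subset H_N$, and eventually $\{\tau\}\cup C\subset\cT_N$. So the supposed counterexample satisfies the conclusion.
\end{proof}

\section{Pivots and their divisor weights}\label{sec:pivots}

We now construct random integers which absorb multiplication by one another, yet remain additively pseudorandom. Let $w$ be a large parameter and put $W=\prod_{p\leq w}p$, so that $\log W\asymp w$.

A \emph{logarithmic variable up to $Z$} is a random integer $\bz\leq Z$, coprime to $W$, with
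$$
\Prob(\bz=z)=\frac1{zS(Z)},\qquad\text{where}\qquad S(Z):=\sum_{z\leq Z,\ (z,W)=1}\frac1z.
$$
It satisfies $\Prob(d\mid\bz)\leq1/d$ for all $d\in\N$. By M\"obius inversion,
\begin{equation}\label{eq:S}
S(Z)=\frac{\varphi(W)}{W}\bigl(\log Z+O(\log w)\bigr)\qquad(Z\geq W).
\end{equation}

Put $a_1=1$, and $a_L=L\sum_{\ell<L}(\ell^2+1)a_\ell$ for $L\geq2$. Let $Z_L=W^{L^2a_L}$. The \emph{pivot of level $L$} is the random integer defined recursively by
$$
\bn_L:=\bq_L\bz_L,\qquad\bq_L:=\prod_{\ell<L}\ \prod_{i=1}^{\mathbf k_\ell}\bn_\ell^{(i)}.
$$
Here $\bz_L$ is a logarithmic variable up to $Z_L$, each $\mathbf k_\ell$ is uniform on $[L]$, each $\bn_\ell^{(i)}$ is a copy of $\bn_\ell$, and all of these are independent. By induction, $\bq_L\leq W^{a_L}$.

\begin{lemma}[Pivots absorb lower pivots]\label{lem:absorb}
Let $\ell<L$ and $\phi:\N\to[0,1]$, and put $\psi(v)=\E\,\phi(v\bn_L)$. Then
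$$
\E\,|\psi(\bn_\ell)-\psi(1)|\leq3L^{-1/2}.
$$
\end{lemma}

\begin{proof}
Define $\psi_k$ in the same way as $\psi$, but with $\mathbf k_\ell$ replaced by the constant $k$. Then $\psi=\E_{k\in[L]}\psi_k$ and $\E\,\psi_k(\bn_\ell)=\psi_{k+1}(1)$. Hence $|\E\,\psi(\bn_\ell)-\psi(1)|\leq1/L$.

Consider $\Phi=\psi_0(\bn_\ell^{(0)}\dotsm\bn_\ell^{(k)})$, a $[0,1]$-valued function of $k+1$ independent copies of $\bn_\ell$. Its conditional expectation given the $i$th copy is $\psi_k(\bn_\ell^{(i)})$. After centring, these are the projections of $\Phi$ onto $k+1$ orthogonal subspaces. By Bessel's inequality, $\psi_k(\bn_\ell)$ has variance at most $1/(k+1)$. The lemma follows, since $\E_{k\in[L]}(k+1)^{-1/2}\leq2L^{-1/2}$.
\end{proof}

For a given level $L\geq2$, define the \emph{divisor weight}
$$
\nu(x):=\E\,\bq_L1_{\bq_L\mid x}\leq W^{a_L}.
$$
Let $I$ be the set of integers in $(Z_L^{1/L},Z_L]$ coprime to $W$. We write $\Elog$ for the average over $x\in I$ with weights proportional to $1/x$.

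\begin{lemma}[The divisor weight is pseudorandom]\label{lem:nu}
Fix $k,A\in\N$ and $L\geq k+A+2$. The following hold as $w\to\infty$, uniformly in multiples $h_1,\dots,h_k$ of $W$ with $|h_l|\leq W^A$, and uniformly in the functions $G$ and $\Phi$.
\begin{enumerate}[\upshape(a)]
\item $\Elog\prod_l\nu(x+h_l)\ll w^{C_0}$, where $C_0$ depends only on $k$ and $L$.
\item If the $h_l$ are distinct, then $\Elog\prod_l\nu(x+h_l)=1+o(1)$.
\item If $G:\N\to[0,1]$, then $\Elog\nu(x)G(x)\geq\E\,G(\bn_L)-1/L-o(1)$.
\item If $\Phi:\N\to[0,W^{ka_L}]$, then $\Elog\Phi(x+h_1)=\Elog\Phi(x)+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Z=Z_L$ and $Z'=Z^{1/L}=W^{La_L}$. Let $Q\leq W^{ka_L}$ be coprime to $W$. The sum of $1/x$ over a residue class modulo $QW$ in $(Z',Z]$ is $\log(Z/Z')/(QW)+O(1/Z')$. So each class modulo $Q$ has logarithmic density $(1+o(1))/Q$ in $I$.

Let $q_1,\dots,q_k$ be independent copies of $\bq_L$. It follows that
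$$
\Elog\prod_l\nu(x+h_l)=(1+o(1))\,\E\,\Xi,
$$
where $\Xi=q_1\dotsm q_k/\operatorname{lcm}(q_1,\dots,q_k)$ if the congruences $x\equiv-h_l\pmod{q_l}$ are compatible, and $\Xi=0$ otherwise.

Condition on all the numbers of factors in the recursive definition. Then $\bq_L$ is a product of at most $J=O_L(1)$ independent logarithmic variables. Hence
\begin{equation}\label{eq:divisible}
\Prob(d\mid\bq_L)\leq\frac1d\prod_p\bigl(v_p(d)+1\bigr)^J\qquad(d\in\N).
\end{equation}
Let $\mathcal S$ be the set of primes dividing at least two of the $q_l$. If $\mathcal S$ is empty then $\Xi=1$, and \eqref{eq:divisible} gives $\Prob(\mathcal S\neq\emptyset)\ll\sum_{p>w}p^{-2}=o(1)$.

If $\Xi\neq0$, then $\mathcal S$ lies in the set $\mathcal Q$ of primes in $(w,Z]$ dividing $\prod_{l<l'}(h_l-h_{l'})$. A prime $p\in\mathcal S$ with $v_p(q_l)=e_l$ contributes the factor $p^{\sum e_l-\max e_l}$ to $\Xi$. Summing over $\mathcal S$ and over these exponents, and using \eqref{eq:divisible}, we find that
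$$
\E\,\Xi1_{\mathcal S\neq\emptyset}\leq\prod_{p\in\mathcal Q}\Bigl(1+\sum_{(e_1,\dots,e_k)\neq0}p^{-\max e_l}\prod_l(e_l+1)^J\Bigr)-1\leq\exp\Bigl(O\Bigl(\sum_{p\in\mathcal Q}\frac1p\Bigr)\Bigr)-1.
$$
The last sum is always at most $\log\log Z+O(1)=\log w+O(1)$, which proves (a). If the $h_l$ are distinct, the primes in $\mathcal Q$ divide a non-zero integer of size $W^{O(1)}$. There are then $O(w/\log w)$ of them, each exceeding $w$, which proves (b).

For $x\in I$ we have $\Prob(\bn_L=x)=\nu(x)/(xS(Z))$. By \eqref{eq:S},
$$
\E\,G(\bn_L)1_{\bn_L\in I}=\bigl(1-1/L+o(1)\bigr)\Elog\nu(x)G(x).
$$
Taking $G=1$ and using (b) with a single factor shows that $\Prob(\bn_L\notin I)=1/L+o(1)$. Part (c) follows.

Finally, the function $1_{(Z',Z]}(x)/x$ differs from its translate by $h_1$ by at most $2W^A/Z'$ in $\ell^1(\Z)$. Translation by $h_1$ preserves coprimality to $W$, and $\sum_{x\in I}1/x\geq1$ for large $w$. This proves (d).
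\end{proof}

\section{Passing to a self-similar limit}\label{sec:limit}

Our multipliers will be monomials in countably many random integers. Let $\Gamma$ be the direct product of $\Q_+$ with the free abelian group, written multiplicatively, on symbols
$$
u_i\quad(i\in\N)\qquad\text{and}\qquad n_{\ell,i}\quad(\ell,i\in\N).
$$
Let $\Gamma^+$ consist of the elements whose rational part lies in $\N$ and whose exponents are all non-negative.

We give the symbols independent random values. The value of $n_{\ell,i}$ is a copy of $\bn_\ell$. The value of $u_i$ is uniform on
$$
\mathcal U:=\Bigl\{W\prod_{p\leq\sqrt w}p^{e_p}\ :\ e_p\in[w^{1/4}]\Bigr\}.
$$
For large $w$ we have $\mathcal U\subset[W^2]$. These values define a random homomorphism $g\mapsto\val g$ from $\Gamma$ to $\Q_+$, which fixes $\Q_+$. If $g\in\Gamma^+$, then $\val g$ is an integer of size $W^{O_g(1)}$. The symbols $u_i$ provide the room for rescaling that is needed in \S\ref{sec:grid}.

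Let $X=\{0,1,\dots,r\}^\Gamma$, with the action $(T_g\omega)(g')=\omega(gg')$. The group $\Gamma$ also acts on the space $M(X)$ of probability measures. Let $X^+$ be the closed set of $\omega\in X$ which are non-zero exactly on $\Gamma^+$. For $v\in\N$, define $\omega_v\in X^+$ by
$$
\omega_v(g):=c(\val gv)\qquad(g\in\Gamma^+).
$$
Put $\xi=\omega_1$. Let $\mu_L\in M(X)$ be the law of $\omega_{\bn_L}$, where the values of the symbols are held fixed and $\bn_L$ is independent of them. Both $\xi$ and $\mu_L$ are functions of the random values of the symbols.

The space $X\times M(X)^\N$ is compact and metrisable. We may therefore fix a sequence of $w\to\infty$ along which $(\xi,\mu_1,\mu_2,\dots)$ converges in law, and we write $\Prob_\infty$ and $\E_\infty$ for the limit. We then fix a sequence of $L\to\infty$ along which the $\Prob_\infty$-law of $(\xi,\mu_L)$ converges. Write $\Prob_*$ and $\E_*$ for this second limit, which is the law of a pair $(\xi,\mu)$.

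Call $(\xi,\mu)\in X\times M(X)$ \emph{self-similar} if $\xi\in X^+$, $\mu(X^+)=1$, and
\begin{equation}\label{eq:selfsimilar}
\operatorname{supp}(\mu)\times\{\mu\}\ \subset\ \overline{\{(T_g\xi,T_g\mu):g\in\Gamma\}}.
\end{equation}

\begin{proposition}[The limit is self-similar]\label{prop:selfsimilar}
The pair $(\xi,\mu)$ is self-similar $\Prob_*$-almost surely.
\end{proposition}

\begin{proof}
The first two requirements are closed conditions, and they hold before taking limits. For \eqref{eq:selfsimilar}, fix a clopen set $U\subset X$. It depends on finitely many coordinates. Let $\mathcal N_0$ be any finite set of symbols that includes all those occurring in these coordinates. For $n=n_{\ell,i}\notin\mathcal N_0$, we have $T_n\omega_v\in U$ if and only if $\omega_{\val nv}\in U$.

Condition on the values of the symbols in $\mathcal N_0$, and apply Lemma \ref{lem:absorb} with $\phi(v)=1_U(\omega_v)$. For $L>\ell$ this gives
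$$
\E\,|(T_n\mu_L)(U)-\mu_L(U)|\leq3L^{-1/2}.
$$
The integrand is a continuous function of $\mu_L$, so we may take both limits. Thus, $\Prob_*$-almost surely,
\begin{equation}\label{eq:fixed}
(T_n\mu)(U)=\mu(U)\qquad\text{for all }n=n_{\ell,i}\notin\mathcal N_0.
\end{equation}

For a finite set $\mathcal N$ of symbols $n_{\ell,i}\notin\mathcal N_0$, let $X_{\mathcal N}$ be the clopen set of $\omega$ with $T_n\omega\notin U$ for all $n\in\mathcal N$. Let $X_\infty$ be the intersection of all the sets $X_{\mathcal N}$. If every symbol of $\mathcal N$ has level $L$, then the same conditioning gives
$$
\E\,\mu_L(U)1_{X_{\mathcal N}}(\xi)=\E\,\mu_L(U)\bigl(1-\mu_L(U)\bigr)^{|\mathcal N|}\leq1/|\mathcal N|.
$$
Letting $w\to\infty$ and then $|\mathcal N|\to\infty$, we obtain $\E_\infty\,\mu_L(U)1_{X_\infty}(\xi)=0$ for each $L$. So, for every $\mathcal N$ and every $L$,
$$
\E_\infty\,\mu_L(U)1_{X_{\mathcal N}}(\xi)\leq\Prob_\infty(\xi\in X_{\mathcal N}\setminus X_\infty).
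$$
Let $L\to\infty$, and then let $\mathcal N$ exhaust the available symbols. We find that $\E_*\,\mu(U)1_{X_\infty}(\xi)=0$. In other words, $\Prob_*$-almost surely,
\begin{equation}\label{eq:visit}
\mu(U)>0\quad\Longrightarrow\quad T_n\xi\in U\text{ for some }n=n_{\ell,i}\notin\mathcal N_0.
\end{equation}

There are countably many pairs $(U,\mathcal N_0)$, so almost surely \eqref{eq:fixed} and \eqref{eq:visit} hold for all of them. Now let $U$ be a clopen neighbourhood of a point of $\operatorname{supp}(\mu)$, and let $U_1,\dots,U_k$ be any clopen sets. Choose one $\mathcal N_0$ that is admissible for all of these sets. We obtain $n$ with $T_n\xi\in U$ and $(T_n\mu)(U_l)=\mu(U_l)$ for each $l$. This proves \eqref{eq:selfsimilar}.
\end{proof}

\section{Thick sets of colours}\label{sec:thick}

In this section we extract the multipliers in \eqref{eq:shape} from a self-similar pair. The result is Proposition \ref{prop:multipliers}, and it needs three preliminary lemmas.

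Fix a F\o lner sequence $(\Psi_N)$ in $\Gamma$. After translating, we may assume that $\Psi_N\subset\Gamma^+$. We identify invariant means $\mean$ on $\Gamma$ with invariant Radon probability measures on the Stone--\v Cech compactification $\beta\Gamma$, and we call $\mean$ \emph{ergodic} if this measure is ergodic. For a bounded function of $(s_1,\dots,s_k)\in\Gamma^k$, we write $\mean^k$ for the iterated mean, taken first in $s_k$ and last in $s_1$. The order matters, and we never change it. The functional $\mean^k$ is positive, and it is invariant under translation of each variable separately.

For $Y\subset[r]$, a finite non-empty $R\subset\Q_+$, and an invariant $\lambda\in M(X)$, put
$$
\Theta_{\lambda,Y,R}(g_1,\dots,g_k):=\lambda\bigl\{\omega:\omega(g_l^{-1}R)\subset Y\text{ for all }l\in[k]\bigr\}.
$$

\begin{lemma}[Limiting distribution]\label{lem:distribution}
There is a probability measure $\theta=\theta_{\lambda,Y,R,k}$ on $[0,1]$, which is a Borel function of $\lambda$, such that for every continuous $\phi$ and every invariant mean $\mean$,
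$$
\mean^k\,\phi(\Theta_{\lambda,Y,R})=\lim_{N\to\infty}\E_{g\in\Psi_N^k}\,\phi\bigl(\Theta_{\lambda,Y,R}(g)\bigr)=\int\phi\,\mathrm d\theta.
$$
\end{lemma}

\begin{proof}
Let $p\in\N$, and let $F$ be the indicator function of $\{\omega:\omega(R)\subset Y\}^p\subset X^p$. Then
$$
\Theta_{\lambda,Y,R}(g)^p=\int\prod_{l\in[k]}F\circ T_{g_l}^{-1}\,\mathrm d\lambda^{\otimes p}.
$$
Let $\bar F$ be the projection of $F$ onto the functions invariant under the diagonal action. The F\o lner averages of $F\circ T_g^{-1}$ converge to $\bar F$ in $L^2$, and its weak average under any invariant mean is also $\bar F$. So, for $\phi(t)=t^p$, the first two expressions in the lemma both equal $\int\bar F^k\,\mathrm d\lambda^{\otimes p}$. The Weierstrass approximation theorem extends this to all continuous $\phi$. Finally, $\theta$ is a pointwise limit of continuous functions of $\lambda$, and hence is Borel.
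\end{proof}

Call $Y$ \emph{$\lambda$-thick} if $\theta_{\lambda,Y,R,k}(\{0\})=0$ for all $R$ and $k$, and write $\cY(\lambda)$ for the family of $\lambda$-thick sets. The empty set is never thick. Enlarging $R$ or $k$ decreases $\Theta$, and so can only increase $\theta(\{0\})$.

Let $\B$ be the Bohr compactification of $\Gamma$, written additively. The natural map $\beta\Gamma\to\B$ sends each invariant mean $\mean$ to Haar measure. For $\phi:\Gamma\to[0,1]$, let $\tilde\phi:\B\to[0,1]$ be its conditional expectation with respect to this map.

\begin{lemma}[Counting lemma]\label{lem:counting}
Let $\mean$ be ergodic, and let $\phi_{ij}:\Gamma\to[0,1]$ for $1\leq i<j\leq K$. Then
$$
\mean^K\prod_{i<j}\phi_{ij}(s_j/s_i)=\int_{\B^K}\prod_{i<j}\tilde\phi_{ij}(z_j-z_i)\,\mathrm dz.
$$
\end{lemma}

\begin{proof}
Let $\phi$ be a bounded real function on $\Gamma$. Let $a,a':\Gamma^K\to[0,1]$ be independent of $s_i$ and of $s_j$ respectively, where $i<j$. We claim that
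\begin{equation}\label{eq:U2}
\bigl|\mean^K\,\phi(s_j/s_i)\,a\,a'\bigr|^4\leq\sum_{\chi\in\widehat\Gamma}|\mean(\phi\bar\chi)|^4.
\end{equation}
Replace $s_i$ by $gs_i$ and $s_j$ by $g's_j$, and average over $g\in\Psi_N$ and $g'\in\Psi_{N'}$. Finite averages commute with $\mean^K$. Apply Cauchy--Schwarz twice to these finite averages, to remove $a$ and $a'$, and then apply Jensen's inequality to $\mean^K$. As $i<j$, the iterated mean of a function of $s=s_j/s_i$ equals its mean in $s$. So the left side of \eqref{eq:U2} is at most
$$
\E_{g_1,g_2\in\Psi_N}\ \mean_s\bigl|\E_{g'\in\Psi_{N'}}\phi(g's/g_1)\phi(g's/g_2)\bigr|^2.
$$
By the mean ergodic theorem, as $N'\to\infty$ this tends to $\E_{g_1,g_2\in\Psi_N}|\mean_s\,\phi(s/g_1)\phi(s/g_2)|^2$. By Wiener's lemma, as $N\to\infty$ the latter tends to the sum of the squared masses of the atoms of the spectral measure of $\phi$. Each character $\chi$ is a unimodular eigenfunction in $L^2(\mean)$, and by ergodicity it spans its eigenspace. The masses are therefore $|\mean(\phi\bar\chi)|^2$, which proves \eqref{eq:U2}.

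Given $\eps>0$, choose continuous $p_{ij}:\B\to[0,1]$ with $\|\tilde\phi_{ij}-p_{ij}\|_2\leq\eps$. By Parseval's identity, the right side of \eqref{eq:U2} is at most $\eps^4$ when $\phi=\phi_{ij}-p_{ij}$. Replacing the factors by the $p_{ij}$ one at a time therefore changes each side of the required identity by at most $K^2\eps$. For continuous functions on $\B$ the identity holds by uniqueness of Haar measure.
\end{proof}

We need a graph which accommodates several sets of colours at once. Given a non-empty finite family $\cY$ and $K_0\geq2$, put $K=K_0^{|\cY|}$ and identify $[K]$ with $[K_0]^{\cY}$ in lexicographic order. Call $i<j$ a \emph{$Y$-edge} if $i$ and $j$ differ only in the coordinate $Y$. In that case $i(Y)<j(Y)$.

\begin{lemma}[Products of cliques]\label{lem:product}
Let $\mean$ be ergodic, and let $\phi_Y:\Gamma\to[0,1]$ for $Y\in\cY$. Suppose that $\mean^{K_0}\prod_{a<b}\phi_Y(s_b/s_a)>0$ for each $Y$. Then
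$$
\mean^K\prod_{Y\in\cY}\ \prod_{Y\text{-edges }i<j}\phi_Y(s_j/s_i)>0.
$$
\end{lemma}

\begin{proof}
Choose $z^Y_a\in\B$, for $Y\in\cY$ and $a\in[K_0]$, according to Haar measure. Choose $\eta_j$, for $j\in[K]$, uniformly from a neighbourhood of $0$. Make all these choices independently, and put
$$
z_j:=\eta_j+\sum_{Y\in\cY}z^Y_{j(Y)}.
$$
Along a $Y$-edge we have $z_j-z_i=z^Y_{j(Y)}-z^Y_{i(Y)}+\eta_j-\eta_i$. Translation is continuous in $L^1(\B)$. Hence, as the neighbourhood shrinks,
$$
\E\prod_Y\prod_{Y\text{-edges}}\tilde\phi_Y(z_j-z_i)\ \longrightarrow\ \prod_Y\int_{\B^{K_0}}\prod_{a<b}\tilde\phi_Y(z_b-z_a)^{K/K_0}\,\mathrm dz.
$$
The limit is positive, by the hypothesis and Lemma \ref{lem:counting}. The law of $(z_1,\dots,z_K)$ is absolutely continuous, so the product on the left is positive on a subset of $\B^K$ of positive Haar measure. A second application of Lemma \ref{lem:counting} completes the proof.
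\end{proof}

\begin{proposition}[Choice of multipliers]\label{prop:multipliers}
Let $(\xi,\mu)$ be self-similar. There are a rational $\kappa>0$, an integer $D\geq1$ and a non-empty family $\cY$ of subsets of $[r]$ with the following property. Let $K_0\geq2$ and $Q\in\N$, let $\cT\subset\Q_+$ be finite and non-empty, and put $K=K_0^{|\cY|}$. Then there are $f_1,\dots,f_D,s_1,\dots,s_K\in\Gamma$ such that:
\begin{enumerate}[\upshape(i)]
\item $\xi\bigl(bs_j/(\tau s_i)\bigr)\in Y$ for all $\tau,b\in\cT$, all $Y\in\cY$ and all $Y$-edges $i<j$;
\item $\E_{j\in[K]}\,\mu\bigl\{\omega:\{\omega(\tau f_\alpha s_j):\alpha\in[D]\}\in\cY\text{ for all }\tau\in\cT\bigr\}>\kappa$;
\item each $s_j$ involves one of the symbols $u_1,u_2,\dots$ that is absent from all of $f_1,\dots,f_D$ and $s_1,\dots,s_{j-1}$;
\item $\tau f_\alpha s_j\in\Gamma^+$ for all $\tau\in\cT$, $\alpha\in[D]$ and $j\in[K]$, and $s_j^e/(f_\alpha s_i^{e+1})\in Qu_1\Gamma^+$ for all $i<j$, $e\in[E]$ and $\alpha\in[D]$.
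\end{enumerate}
\end{proposition}

It is essential that $\kappa$ and $D$ do not depend on $\cT$, although $f_1,\dots,f_D$ may.

\begin{proof}
\emph{Step 1: the family $\cY$.} Let $\mathcal X\subset X\times M(X)$ be the orbit closure in \eqref{eq:selfsimilar}. Let $\pi$ be a weak limit point of the measures $\E_{g\in\Psi_N}\,T_g\mu\times\delta_{T_g\mu}$. Then $\pi$ is invariant, and by self-similarity it is supported on $\mathcal X$. Moreover,
\begin{equation}\label{eq:disintegrate}
\int F(\omega,\lambda)\,\mathrm d\pi(\omega,\lambda)=\iint F(\omega',\lambda)\,\mathrm d\lambda(\omega')\,\mathrm d\pi(\omega,\lambda).
\end{equation}
Indeed, this holds for continuous $F$ by passing to the limit, and hence for all bounded Borel $F$. Since $\Psi_N\subset\Gamma^+$, we have $\omega(1)\neq0$ almost surely.

We use the ergodic decomposition in the form due to Varadarajan \cite{Varadarajan}. There is a Borel map $\omega\mapsto\lambda_\omega$ from $X$ to its ergodic measures such that $\lambda=\int\lambda_\omega\,\mathrm d\lambda(\omega)$ for every invariant $\lambda$, and such that $\lambda_\omega=\lambda$ for $\lambda$-almost all $\omega$ when $\lambda$ is ergodic. Put $\Lambda(\omega)=\cY(\lambda_\omega)$. This is a Borel function with finitely many values. So \eqref{eq:disintegrate} shows that $\pi$-almost every $(\omega,\lambda)$ satisfies
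\begin{equation}\label{eq:typical}
\lambda\{\omega':\Lambda(\omega')=\Lambda(\omega)\}>0,\qquad\omega(1)\neq0,\qquad\lambda\{\omega':\omega'(1)=0\}=0.
\end{equation}

Choose an ergodic component $\rho$ of $\pi$, supported on $\mathcal X$, for which \eqref{eq:typical} holds almost surely. Its first marginal $\lambda_0$ is ergodic, and we set
$$
\cY:=\cY(\lambda_0),\qquad\bar\mu:=\int\lambda\,\mathrm d\rho(\omega,\lambda).
$$
Both $\lambda_0$ and $\bar\mu$ are invariant, so \eqref{eq:typical} shows that they are concentrated on $[r]^\Gamma$. In particular $[r]\in\cY$. Since $\Lambda(\omega)=\cY$ for $\rho$-almost every $(\omega,\lambda)$, it also follows from \eqref{eq:typical} that $\bar\mu\{\Lambda=\cY\}>0$.

\smallskip
\emph{Step 2: the elements $f_\alpha$.} By the definition of thickness and the monotonicity of $\theta(\{0\})$, there are $k$, $R_0$, $\eps\in(0,1)\cap\Q$ and a Borel set $X_0\subset\{\Lambda=\cY\}$ with $\bar\mu(X_0)>\eps$, such that
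$$
\theta_{\lambda_\omega,Y,R_0,k}(\{0\})>\eps\qquad(\omega\in X_0,\ Y\subset[r],\ Y\notin\cY).
$$
We put $D=2^rk|R_0|$ and $\kappa=\eps^{2^r+1}/4$.

Now let $K_0$, $Q$ and $\cT$ be given, and put $\delta=1/(2^{r+1}|\cT|)$. For each $Y\notin\cY$, choose $g^Y\in\Psi_N^k$ uniformly and independently. Let $\omega\in X_0$. By Lemma \ref{lem:distribution}, for large $N$ the probability that
\begin{equation}\label{eq:rare}
\Theta_{\lambda_\omega,Y,R_0}(g^Y)<\delta\qquad\text{for all }Y\notin\cY
\end{equation}
is at least $\eps^{2^r}$. By Fatou's lemma, we can fix $N$ and the $g^Y$ so that \eqref{eq:rare} holds on a set of $\omega$ of $\bar\mu$-measure at least $4\kappa$.

List the elements of $F:=\bigcup_{Y\notin\cY}\bigcup_{l\in[k]}(g^Y_l)^{-1}R_0$ as $f_1,\dots,f_D$, with repetitions if necessary. Define the clopen set
$$
\mathcal G:=\{\omega':\omega'(\tau F)\in\cY\text{ for all }\tau\in\cT\}.
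$$
A point $\omega'\in[r]^\Gamma$ outside $\mathcal G$ has $\omega'(\tau F)=Y$ for some $\tau\in\cT$ and some $Y\notin\cY$. By invariance and the union bound, $\lambda_\omega(\mathcal G)\geq1-2^r|\cT|\delta=1/2$ for $\bar\mu$-almost every $\omega$ satisfying \eqref{eq:rare}. Therefore
\begin{equation}\label{eq:good}
\bar\mu(\mathcal G)\geq2\kappa.
\end{equation}

\smallskip
\emph{Step 3: an ergodic mean.} The map $g\mapsto(T_g\xi,T_g\mu)$ extends to a continuous equivariant surjection $\beta\Gamma\to\mathcal X$. So $\rho$ has a lift to $\beta\Gamma$, and averaging over F\o lner sets gives an invariant lift. Since $\rho$ is ergodic, its invariant lifts form a closed face of the set of invariant measures. Let $\mean$ be an extreme point of this face. Then $\mean$ is ergodic, and
\begin{equation}\label{eq:generic}
\mean_g\,\Phi(T_g\xi,T_g\mu)=\int\Phi\,\mathrm d\rho\qquad\text{for all continuous }\Phi.
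\end{equation}

\smallskip
\emph{Step 4: the elements $s_j$.} Let $R=\{b/\tau:\tau,b\in\cT\}$. For $Y\in\cY$, let $\phi_Y$ be the indicator function of $\{g:\xi(gR)\subset Y\}$. Put $\gamma_j=\mean^j\prod_{a<b\leq j}\phi_Y(s_b/s_a)$, so that $\gamma_1=1$. By \eqref{eq:generic},
$$
\mean_{s_{j+1}}\prod_{a\leq j}\phi_Y(s_{j+1}/s_a)=\Theta_{\lambda_0,Y,R}(s_1,\dots,s_j).
$$
Lemma \ref{lem:distribution} then gives
$$
\gamma_{j+1}\geq\eta\bigl(\gamma_j-\theta_{\lambda_0,Y,R,j}([0,2\eta])\bigr)\qquad\text{for every }\eta>0.
$$
As $Y$ is $\lambda_0$-thick, it follows by induction that every $\gamma_j$ is positive. By Lemma \ref{lem:product}, the set $\mathcal E\subset\Gamma^K$ of tuples satisfying (i) has $\mean^K(\mathcal E)>0$.

Put $\psi(g)=(T_g\mu)(\mathcal G)$, so that the left side of (ii) is $\E_{j\in[K]}\psi(s_j)$. By \eqref{eq:good} and \eqref{eq:generic}, we have $\mean(\psi)=\bar\mu(\mathcal G)\geq2\kappa$. The set $\mathcal E$ is invariant under simultaneous translation of all the variables. Hence, by the mean ergodic theorem in $L^2(\mean)$,
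$$
\mean^K\bigl(1_{\mathcal E}\,\psi(s_j)\bigr)=\lim_{N\to\infty}\mean^K\bigl(1_{\mathcal E}\,\E_{g\in\Psi_N}\psi(gs_j)\bigr)=\mean(\psi)\,\mean^K(\mathcal E)\geq2\kappa\,\mean^K(\mathcal E).
$$
Averaging over $j$, we see that the tuples satisfying both (i) and (ii) form a set of positive iterated mean.

It remains to check that (iii) and (iv) hold on a set of iterated mean one. Given $s_1,\dots,s_{j-1}$, the elements $s_j$ violating (iii) form a subgroup of infinite index, which has mean zero. Also $\mean(\Gamma^+)=\rho\{\omega(1)\neq0\}=1$, and so $\mean(g\Gamma^+)=1$ for every $g$. Given $s_1,\dots,s_{j-1}$, the conditions on $s_j$ in (iv) hold on a finite intersection of sets of the form $g\Gamma^+$.
\end{proof}

\section{From a random pivot to a dense grid}\label{sec:grid}

Condition (ii) of Proposition \ref{prop:multipliers} concerns a single random pivot, whereas Proposition \ref{prop:recurrence} needs many good points in one grid. The next result passes from the first to the second. Given $f_1,\dots,f_D,s_1,\dots,s_K\in\Gamma$, define a random linear map $h\mapsto\val h$ from $V_{K,D}$ to $\Q$ by
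\begin{equation}\label{eq:evaluate}
\val{v_{i,j,e,\alpha}}:=\frac{\val{s_j}^e}{\val{f_\alpha}\val{s_i}^{e+1}}.
\end{equation}

\begin{proposition}[A grid of typical points]\label{prop:grid}
Let $H\subset V_{K,D}$ be finite and non-empty, with all coordinates in $Q^{-1}\Z$. Suppose that the $f_\alpha$ and $s_j$ satisfy \textup{(iii)} and \textup{(iv)} of Proposition \ref{prop:multipliers}, and let $L$ be sufficiently large in terms of these data. For each $j\in[K]$, let $G_j:\N\to[0,1]$ be a function determined by $w$, $\val{s_j}$ and $\val{f_1},\dots,\val{f_D}$. Then, with probability $1-o(1)$ as $w\to\infty$, there is $n\in\N$ such that $n+\val h\in\N$ for all $h\in H$ and
$$
\E_{j\in[K]}\E_{h\in H}\,G_j(n+\val h)\geq\E_{j\in[K]}\,\E\,G_j(\bn_L)-2/L.
$$
The last expectation is over $\bn_L$ alone.
\end{proposition}

\begin{proof}
By (iv), each $\val h$ is a multiple of $W$, and $2|\val h|\leq W^A$ for some $A$ depending only on the data. Take $L\geq2|H|+A+2$. Then Lemma \ref{lem:nu} applies to products of at most $2|H|$ weights, with some exponent $C_0$ in part (a).

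For each $j$, select a symbol as in (iii). We condition on the values of all the other symbols, and our estimates will be uniform in these values. The $\val{f_\alpha}$ are now constant, and what remains is a uniformly random $\vu\in\mathcal U^K$. By \eqref{eq:evaluate}, each $h\in H$ gives a Laurent polynomial in variables $S_i=\val{s_i}$. Let $\mathcal H$ be the set of distinct Laurent polynomials obtained in this way. For $\eta\in\mathcal H$, write $\eta(\vu)$ for its value, which is defined for all $\vu\in\Q_+^K$. Call $\vu$ \emph{generic} if the numbers $\eta(\vu)$, for $\eta\in\mathcal H$, are distinct.

\smallskip
\emph{Rescalings that fix $G_j$.} Fix $j\in[K]$. Let $\mathcal D$ be the set of products of $C_1$ distinct primes up to $\sqrt w$, where the constant $C_1$ is so large that $|\mathcal D|\geq w^{C_0+1}$ for large $w$. Let $\vd=(d_1,\dots,d_K)$ have $d_j=1$, with the other coordinates independent and uniform on $\mathcal D$.

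By (iii), the matrix of exponents of the selected symbols in $s_1,\dots,s_K$ is triangular, with determinant $\Delta\neq0$. Using its adjugate, we can multiply the coordinates of $\vu$ by fixed Laurent monomials in $\vd$, so that each $\val{s_i}$ is multiplied by $d_i^\Delta$. Write $\vd*\vu$ for the result. This operation leaves $G_j$ unchanged. It alters $O(1)$ prime exponents, each by $O(1)$. Therefore, if $\Phi$ is bounded by $O(1)$ and vanishes outside $\mathcal U^K$, then
\begin{equation}\label{eq:rescale}
\E_{\vu\in\mathcal U^K}\,\Phi(\vd*\vu)=\E_{\vu\in\mathcal U^K}\,\Phi(\vu)+O(w^{-1/4}).
\end{equation}

The monomials $S_{i'}^eS_i^{-e-1}$ all have total degree $-1$, and each involves two variables. So they remain distinct and non-constant after $S_j$ is set equal to $1$. It follows that, for distinct $\eta,\eta'\in\mathcal H$ and any $\vu$,
\begin{equation}\label{eq:nonconstant}
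(\eta-\eta')(\vd*\vu)\quad\text{is a non-constant Laurent polynomial in }(d_i)_{i\neq j}.
\end{equation}
By the Schwartz--Zippel lemma, a non-zero Laurent polynomial with bounded exponents vanishes with probability $O(1/|\mathcal D|)$ at a point whose coordinates are independent and uniform on $\mathcal D$. Together with \eqref{eq:rescale}, this shows that a proportion $1-o(1)$ of $\vu\in\mathcal U^K$ are generic.

\smallskip
\emph{The other weights do not bias a given point.} Fix also $\eta_0\in\mathcal H$. For generic $\vu\in\mathcal U^K$, put
$$
\Pi_{\vu}(x):=\prod_{\eta\in\mathcal H\setminus\{\eta_0\}}\nu\bigl(x+(\eta-\eta_0)(\vu)\bigr),\qquad\beta(\vu):=\Elog G_j(x)\nu(x)\bigl(\Pi_{\vu}(x)-1\bigr).
$$
By Lemma \ref{lem:nu}(b), we have $\beta(\vu)=O(1)$. For all other $\vu$, put $\Pi_{\vu}=1$ and $\beta(\vu)=0$. We claim that
\begin{equation}\label{eq:unbiased}
\E_{\vu\in\mathcal U^K}|\beta(\vu)|=o(1).
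\end{equation}

By \eqref{eq:rescale}, it is enough to show that $\E_{\vd}|\beta(\vd*\vu)|=o(1)$, uniformly in $\vu\in\mathcal U^K$. Let $\epsilon_{\vd}\in\{0,\pm1\}$ be the sign of $\beta(\vd*\vu)$. Since $G_j$ does not depend on $\vd$, the Cauchy--Schwarz inequality in $x$ gives
$$
\bigl(\E_{\vd}|\beta(\vd*\vu)|\bigr)^2\leq\bigl(\Elog\nu(x)\bigr)\ \E_{\vd,\vd'}\,\epsilon_{\vd}\,\epsilon_{\vd'}\,\Elog\nu(x)\bigl(\Pi_{\vd*\vu}(x)-1\bigr)\bigl(\Pi_{\vd'*\vu}(x)-1\bigr).
$$
A term contributes only if $\vd*\vu$ and $\vd'*\vu$ are generic elements of $\mathcal U^K$. The shifts within each of the two products are then distinct and non-zero.

If no shift is common to the two products, we expand the brackets and apply Lemma \ref{lem:nu}(b) four times. The inner average is then $1-1-1+1+o(1)$. By \eqref{eq:nonconstant}, a common shift is the vanishing of one of $O(1)$ non-zero Laurent polynomials in $(\vd,\vd')$. This has probability $O(1/|\mathcal D|)$, so by Lemma \ref{lem:nu}(a) such terms contribute $O(w^{C_0}/|\mathcal D|)=o(1)$. This proves \eqref{eq:unbiased}.

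\smallskip
\emph{Choice of $n$.} Put $M(x)=\prod_{\eta\in\mathcal H}\nu(x+\eta(\vu))$. By \eqref{eq:unbiased} and Markov's inequality, with probability $1-o(1)$ the point $\vu$ is generic and $|\beta(\vu)|\leq1/(2L)$ for all choices of $j$ and $\eta_0$. Suppose that this is so. Then $\Elog M(x)=1+o(1)$. Moreover, for $j\in[K]$ and $h\in H$, parts (d) and (c) of Lemma \ref{lem:nu} give
$$
\Elog M(x)G_j(x+\val h)\geq\Elog\nu(x)G_j(x)-\frac1{2L}-o(1)\geq\E\,G_j(\bn_L)-\frac3{2L}-o(1).
$$
Averaging over $j$ and $h$, we see that some $x\in I$ can be taken as $n$. Every element of $I$ exceeds $W^A$, so $n+\val h\in\N$ for all $h\in H$.
\end{proof}

\section{Obtaining a monochromatic configuration}\label{sec:final}

We can now prove the three theorems of \S\ref{sec:intro}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
To a self-similar pair $(\xi,\mu)$ we attach the following data, in order.
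\begin{enumerate}[(1)]
\item Take $\kappa$, $D$ and $\cY$ from Proposition \ref{prop:multipliers}.
\item Choose an integer $K_0\geq2$ with $K_0>2r^D/\kappa$, and put $K=K_0^{|\cY|}$. Let $\Sigma_0\subset[r]^D$ consist of the vectors whose set of entries belongs to $\cY$.
\item Take $\cT$ and $H$ from Proposition \ref{prop:recurrence}, with $\kappa/2$ in place of $\kappa$. Let $Q$ be a common denominator for the coordinates of the elements of $H$.
\item Take $f_1,\dots,f_D,s_1,\dots,s_K$ satisfying (i)--(iv) of Proposition \ref{prop:multipliers}.
\end{enumerate}
There are only countably many possibilities for these data. For each of them, conditions (i) and (ii) define an open set $\mathcal O\subset X\times M(X)$, while (iii) and (iv) do not refer to $(\xi,\mu)$. By Proposition \ref{prop:selfsimilar}, we can fix one choice of the data with $\Prob_*((\xi,\mu)\in\mathcal O)>0$.

Since $\mathcal O$ is open, we have $\Prob_\infty((\xi,\mu_L)\in\mathcal O)>0$ for arbitrarily large $L$. Fix such an $L\geq4/\kappa$, large enough for Proposition \ref{prop:grid}. Using openness again, $\Prob((\xi,\mu_L)\in\mathcal O)$ is bounded away from zero for all large $w$ in our sequence.

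Let $G_j$ be the indicator function of the set of $v\in\N$ such that
$$
\bigl(c(\tau\val{f_\alpha s_j}v)\bigr)_{\alpha\in[D]}\in\Sigma_0\qquad\text{for all }\tau\in\cT.
$$
For a suitable large $w$, we can fix values of the symbols for which $(\xi,\mu_L)\in\mathcal O$ and the conclusion of Proposition \ref{prop:grid} holds. From now on nothing is random except $\bn_L$. Condition (ii) for $\mu_L$ says that $\E_j\E\,G_j(\bn_L)>\kappa$. So there is $n\in\N$ for which the functions
$$
\chi_{j,\tau}(h):=\Bigl(c\bigl(\tau\val{f_\alpha s_j}(n+\val h)\bigr)\Bigr)_{\alpha\in[D]}
$$
satisfy \eqref{eq:dense} with $\kappa/2$ in place of $\kappa$.

Let $\sigma_1,\dots,\sigma_K$ be given by Proposition \ref{prop:recurrence}. Some $\sigma\in\Sigma_0$ occurs at least $\kappa K/(2r^D)>K/K_0$ times among them. Let $Y\in\cY$ be its set of entries. The set $[K_0]^{\cY}$ is a union of $K/K_0$ lines in the direction $Y$. Hence there is a $Y$-edge $i<j$ with $\sigma_i=\sigma_j=\sigma$. Take $\tau$, $C$ and $h$ satisfying \eqref{eq:types} for this pair.

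By (i), for each $b\in C$ the number $(b/\tau)\val{s_j/s_i}$ is a positive integer whose colour lies in $Y$. As $C$ is rich, there is $\vb\in\cR\cap C^m$ such that all the coordinates of
$$
\vy:=\tau^{-1}\val{s_j/s_i}\,\vb\ \in\ \cR
$$
have the same colour $\gamma\in Y$. Choose $\alpha\in[D]$ with $\sigma(\alpha)=\gamma$, and put
$$
x:=\tau\val{f_\alpha s_i}(n+\val h).
$$

Given $P\in\cP$, let $v=\sum_e\tau^{-e-1}P_e(\vb)v_{i,j,e,\alpha}$, which lies in $S_{ij}(\tau,C)$. By \eqref{eq:evaluate},
$$
\tau\val{f_\alpha s_i}\val v=\sum_e\tau^{-e}\val{s_j/s_i}^eP_e(\vb)=P(\vy).
$$
Consequently
$$
x+P(\vy)=\tau\val{f_\alpha s_i}(n+\val{h+v})\qquad\text{and}\qquad\bigl(x+P(\vy)\bigr)y_l=b_l\val{f_\alpha s_j}(n+\val{h+v}).
$$
The colours of these two numbers are the $\alpha$th entries of $\chi_{i,\tau}(h+v)$ and $\chi_{j,b_l}(h+v)$. By \eqref{eq:types}, both equal $\sigma(\alpha)=\gamma$.
\end{proof}

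Theorem \ref{thm:dilate} is the case $m=1$ and $\cR=\Q_+$, after adjoining $0$ to $\cP$.

\begin{proof}[Proof of Theorem \ref{thm:AB}]
By Brauer's theorem \cite{Brauer}, every finite colouring of $\N$ has a $k$-term progression with the same colour as its common difference. So the tuples
$$
(d,\ y,\ y+d,\ \dots,\ y+(k-1)d)\qquad(d,y\in\Q_+)
$$
form a regular cone. Apply Theorem \ref{thm:main} to this cone, with $\cP$ consisting of the linear forms $id$ and $y+id$ for $0\leq i\leq2k-2$. Put
$$
A=\{x+id:0\leq i<k\}\qquad\text{and}\qquad B=\{y+id:0\leq i<k\}.
$$
Then $A+B=\{x+y+id:0\leq i\leq2k-2\}$. The colour class provided by Theorem \ref{thm:main} therefore contains $d$, $A$, $B$, $A+B$ and $A\cdot B$.
\end{proof}

\appendix
\section{Notation}\label{sec:notation}

\subsection{Standard conventions}
The sets $\N$ and $\Q_+$ are the positive integers and the positive rationals, and $[N]=\N\cap[1,N]$. We write $v_p$ for the $p$-adic valuation and $\varphi$ for Euler's function. For sets of numbers, $A+B$ and $A\cdot B$ are the sets of pairwise sums and pairwise products.

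A symbol $\E$ with a subscript denotes an average over the indicated variables, which is uniform when the range is a finite set. Without a subscript it denotes expectation. The terms $O(\cdot)$, $o(\cdot)$ and $\ll$ in \S\S\ref{sec:pivots}, \ref{sec:limit} and \ref{sec:grid} refer to $w\to\infty$ with the other parameters fixed. Spaces of probability measures carry the weak topology.

\subsection{Local conventions}
For $\omega\in X$ and $F\subset\Gamma$, we write $\omega(F)$ for the set of values $\{\omega(f):f\in F\}$. Angle brackets denote numerical values, both of elements of $\Gamma$ (\S\ref{sec:limit}) and of elements of $V_{K,D}$ (see \eqref{eq:evaluate}). The weight $\nu$, the set $I$ and the average $\Elog$ all depend on $w$ and on the level $L$. A subscript on a mean $\mean$ indicates the variable being averaged, and the mean of a set is the mean of its indicator function.

\end{document}
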